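\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Cst}{\mathrm{C}^*}
\newcommand{\Cont}{\mathrm{C}}
\newcommand{\Boot}{\mathcal{B}}
\newcommand{\Comp}{\mathcal{K}}
\newcommand{\Hils}{\mathcal{H}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}

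\begin{document}

\title[Nuclear algebras outside the equivariant bootstrap class]{Nuclear C*-algebras outside\\ the equivariant bootstrap class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant form of the UCT problem has a negative answer for groups with property~(T). Any countable group with an infinite Kazhdan subgroup has an action on the CAR algebra that is not equivariantly KK-equivalent to any action on a type~I C*-algebra. For a connected Lie group there is a dichotomy. If no non-compact simple factor has property~(T), then the equivariant bootstrap class is detected by the ordinary UCT for a single crossed product. Otherwise, some action on the stabilised Cuntz algebra $\mathcal O_2$ lies outside it. The obstruction is an index that counts the copies of the diagonal in a Kasparov cycle.
\end{abstract}

\maketitle

\section{Introduction}
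\label{sec:intro}

This article is about the equivariant bootstrap class, which Dell'Ambrogio, Emerson and Meyer \cite{DEM} introduced as the domain of their homological Lefschetz formula. The aim is to decide whether it contains all group actions on nuclear $\Cst$-algebras.

Let $A$ be a separable $\Cst$-algebra. By the work of Rosenberg and Schochet \cite{RS}, the following are equivalent:
\begin{enumerate}
\item $A$ satisfies the Universal Coefficient Theorem (UCT);
\item $A$ is $\KK$-equivalent to a $\Cst$-algebra of type~I.
\end{enumerate}
The UCT problem asks whether they hold for all nuclear $A$. The second condition still makes sense if a second countable, locally compact group $G$ acts on $A$. Let $\Boot^G$ be the class of separable $G$-$\Cst$-algebras that are $\KK^G$-equivalent to an action on a separable type~I $\Cst$-algebra. For compact $G$ this is the equivariant bootstrap class, by \cite[Theorem 3.10]{DEM}. The \emph{equivariant UCT problem} for $G$ asks whether every separable nuclear $G$-$\Cst$-algebra belongs to $\Boot^G$.

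For finite groups, the structure of $\Boot^G$ is by now well understood \cite{MNad,BD}, and membership in $\Boot^G$ is the hypothesis under which actions are classified by $\K$-theoretic invariants \cite{Meyer}. Much less is known about which actions satisfy this hypothesis. Skandalis \cite{Sk} used Kazhdan's property~(T) to find $\Cst$-algebras without the UCT. His algebras are not $\KK$-equivalent to nuclear ones. As far as we know, no nuclear algebra outside $\Boot^G$ has been found before, for any group $G$.

We will place property~(T) in the acting group and keep the algebra nuclear. This takes two steps: an obstruction, and a supply of actions to which it applies.

Section~\ref{sec:index} contains the obstruction. Let $\varphi\colon A\to M$ be an equivariant homomorphism to a finite von Neumann algebra. A Kasparov cycle from $A$ to $M$ gives a Hilbert space bimodule. The copies of the ``diagonal'' bimodule $L^2M$ in it correspond to vectors that are both invariant and central. Under a spectral gap condition, the Fredholm operator of the cycle compresses to these vectors and has a real-valued index there. The index of $\varphi$ itself is $1$. If $\varphi(A)''$ has type $\mathrm{II}_1$, then the index vanishes on all morphisms that factor through a type~I algebra. The simplest application is to the action of $\mathrm{Sp}_4(\Z)$ on a four-dimensional noncommutative torus (Example~\ref{exa:torus}).

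In Section~\ref{sec:CAR} we produce the spectral gap for an arbitrary infinite Kazhdan group. Such a group need not have any useful linear representations, so we use error-correcting codes on its Cayley graph. The two steps together give the following:

\begin{theorem}
\label{the:CAR}
Let $\Gamma$ be a countable group that has an infinite subgroup with property~\textup{(T)}. There is an action of $\Gamma$ on the CAR algebra $\Mat_{2^\infty}$ that does not belong to $\Boot^\Gamma$, although its restriction to each finite subgroup $H$ belongs to $\Boot^H$.
\end{theorem}

The same index shows that this action is not dualisable in $\KK^\Gamma$, so that the Lefschetz index of \cite{DEM} is not defined for it.

For connected Lie groups we determine exactly when this happens. The quotient of a connected Lie group $G$ by its largest closed, normal, amenable subgroup is a product of non-compact simple Lie groups with trivial centre. We call these the \emph{non-compact simple factors} of $G$. Such a factor has property~(T) unless it is locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, see \cite{BHV}.

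\begin{theorem}
\label{the:Lie}
Let $G$ be a connected Lie group, $K\subseteq G$ a maximal compact subgroup and $T\subseteq K$ a maximal torus.
\begin{enumerate}
\item If no non-compact simple factor of $G$ has property~\textup{(T)}, then a separable $G$-$\Cst$-algebra $A$ belongs to $\Boot^G$ if and only if $A\rtimes T$ satisfies the UCT.
\item Otherwise, there is an action of $G$ on $\mathcal O_2\otimes\Comp$ that is zero in $\KK^K$ and does not belong to $\Boot^G$.
\end{enumerate}
\end{theorem}

Crossed products by $T$ preserve nuclearity, and any $\Cst$-algebra may be given the trivial action. Hence we get:

\begin{corollary}
The equivariant UCT problem for a connected Lie group has a negative answer if some non-compact simple factor has property~\textup{(T)}. For all other connected Lie groups it is equivalent to the ordinary UCT problem.
\end{corollary}

The first part of Theorem~\ref{the:Lie} follows quickly from results of Meyer and Nest \cite{MN2} and Kasparov \cite{Kas}; we explain this in Section~\ref{sec:bootstrap}. The second part is proved in Section~\ref{sec:Lie}, by inducing the actions of Section~\ref{sec:CAR} from a lattice.

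Our method needs a non-amenable group. It does not decide the ordinary UCT problem, nor the equivariant one for finite groups.

\section{The bootstrap class for a locally compact group}
\label{sec:bootstrap}

We use the triangulated structure on $\KK^G$ from \cite{MN1}. Objects of $\KK^G$ are separable. The argument for \cite[Theorem 3.10]{DEM} shows that $\Boot^G$ is localising also for non-compact $G$. We recall it because we need a by-product.

\begin{proposition}
\label{pro:localising}
The class $\Boot^G$ is closed under suspensions, cones of morphisms, countable direct sums and retracts. Tensor products with type~I algebras, restriction along continuous group homomorphisms and induction from closed subgroups preserve the bootstrap classes. Any morphism in $\KK^G$ between nuclear algebras has a nuclear cone.
\end{proposition}

\begin{proof}
Apart from cones and retracts, all these constructions preserve type~I algebras. A triangulated subcategory with countable direct sums is closed under retracts. So only cones need an argument.

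Represent $x\in\KK^G_1(A,B)$ by a cycle $(E,\pi,F)$ with a full Hilbert module $E$ and a self-adjoint contraction $F$. Let $\Comp(L^2G)\otimes A$ act on $E'=L^2(G,E)$ by $\pi'=\id\otimes\pi$. The operator $(F'\xi)(g)=g(F)\xi(g)$ is $G$-invariant, and $(F'-1\otimes F)\pi'(b)$ is compact for all $b$. With $p=(1+F')/2$, the map $b\mapsto p\pi'(b)p$ defines an equivariantly semisplit extension
\[
\Comp(E')\rightarrowtail D\twoheadrightarrow\Comp(L^2G)\otimes A.
\]
Its class is $x$, up to Morita equivalence. Thus $D$ is a cone of $x$ up to suspension. If $A$ and $B$ are both of type~I or both nuclear, then so is $D$.
\end{proof}

Let $G$, $K$ and $T$ be as in Theorem~\ref{the:Lie}, let $\mathfrak p$ be the cotangent space of $G/K$ at the base point, and let $\mathsf P=\Ind_K^G\Cont_0(\mathfrak p)$. Kasparov \cite[Section 5]{Kas} constructs morphisms $\mathsf D\colon\mathsf P\to\C$ and $\eta\colon\C\to\mathsf P$ in $\KK^G$ that become inverse to each other in $\KK^K$. Let $\gamma_G=\mathsf D\circ\eta$.

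\begin{lemma}
\label{lem:gamma_part}
If $A\in\Boot^G$, then $A\rtimes T$ satisfies the UCT. If $A\rtimes T$ satisfies the UCT, then $A\in\Boot^K$. If $A\in\Boot^K$, then $\mathsf P\otimes A\in\Boot^G$.
\end{lemma}

\begin{proof}
A $T$-$\Cst$-algebra $A$ belongs to $\Boot^T$ if and only if $A\rtimes T$ satisfies the UCT; see \cite{MN2} and the proof of \cite[Theorem 3.5]{DEM}. This gives the first statement. The group $K$ is connected, and the index of the Dolbeault operator on $K/T$ is the trivial representation. Hence $A$ is a retract of $\Cont(K/T)\otimes A\cong\Ind_T^KA$ in $\KK^K$. This gives the second statement. The third follows from $\mathsf P\otimes A\cong\Ind_K^G(\Cont_0(\mathfrak p)\otimes A)$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the:Lie}.(1)}]
The product $G'$ of the non-compact simple factors of $G$ has the Haagerup property, so that $\gamma_{G'}=1$ by \cite{HK}. The quotient map $G\to G'$ has amenable kernel and therefore pulls $\gamma_{G'}$ back to $\gamma_G$ by \cite[Theorem 5.9]{Kas}. Thus $\gamma_G=1$, and $A$ is a retract of $\mathsf P\otimes A$. Now apply Lemma~\ref{lem:gamma_part}.
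\end{proof}

\section{The diagonal index of a Kasparov morphism}
\label{sec:index}

Throughout this section, $\Gamma$ is a countable group and $A$ is a separable, unital $\Gamma$-$\Cst$-algebra. We fix a von Neumann algebra $M$ with a faithful normal tracial state $\tau$, a $\tau$-preserving action of $\Gamma$ on $M$, and a unital equivariant $^*$-homomorphism $\varphi\colon A\to M$. The algebra $M$ is usually not separable. This is harmless because it only occurs in the second variable of $\KK^\Gamma$.

\subsection{Rigid homomorphisms}

A \emph{bimodule} is a Hilbert space $\Hils$ with a unital representation of $A$ and a commuting unital, normal right action $\rho$ of $M$. It is \emph{covariant} if it also carries a unitary representation $U$ of $\Gamma$ with $U_g(a\xi x)=g(a)(U_g\xi)g(x)$. A vector $\xi$ is \emph{central} if $a\xi=\xi\varphi(a)$ for all $a\in A$. We call $\xi$ \emph{fixed} if it is central and $\Gamma$-invariant, and we write $P$ for the orthogonal projection onto the fixed vectors.

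The following notion is an equivariant variant of the rigidity properties of Connes and Jones \cite{CJ} and Popa \cite{Popa}.

\begin{definition}
\label{def:rigid}
We call $\varphi$ \emph{rigid} if there are finite subsets $\Sigma_\Gamma\subseteq\Gamma$ and $\Sigma_A\subseteq A$ and a constant $C>0$ such that
\begin{equation}
\label{eq:rigid}
\|\xi-P\xi\|^2\le C\Bigl(\sum_{g\in\Sigma_\Gamma}\|U_g\xi-\xi\|^2+\sum_{a\in\Sigma_A}\|a\xi-\xi\varphi(a)\|^2\Bigr)
\end{equation}
for all vectors $\xi$ in all covariant bimodules.
\end{definition}

\begin{lemma}
\label{lem:T_rigid}
Let $\Gamma$ act on a countable group $N$ such that $N\rtimes\Gamma$ has property~\textup{(T)}. Assume that $A$ is generated by unitaries $u_n$ for $n\in N$ with $u_nu_m\in\C u_{nm}$ and $g(u_n)\in\C u_{g(n)}$. Then $\varphi$ is rigid.
\end{lemma}

\begin{proof}
The operators $W_n\xi=u_n\xi\varphi(u_n)^*$ and $U_g$ form a unitary representation of $N\rtimes\Gamma$ because the scalars cancel. Its invariant vectors are the fixed vectors, and $\|W_n\xi-\xi\|=\|u_n\xi-\xi\varphi(u_n)\|$. The group $N\rtimes\Gamma$ has a finite generating set contained in $N\cup\Gamma$. Any finite generating set is a Kazhdan set, and this gives \eqref{eq:rigid}.
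\end{proof}

\subsection{Construction of the index}

Let $Q\subseteq M$ be the von Neumann algebra of $\Gamma$-invariant elements that commute with $\varphi(A)$. The fixed vectors in a covariant bimodule form a right $Q$-module. The fixed vectors in $L^2M$ are exactly those in $L^2Q$.

A family $(\eta_i)$ in a normal right $Q$-module is called \emph{$Q$-orthonormal} if there are projections $e_i\in Q$ with $\langle\eta_i,\eta_jq\rangle=\delta_{ij}\tau(e_iq)$ for all $q\in Q$. Any such family extends to one that generates the module. For a generating family, $\Tr_Q(X)=\sum_i\langle\eta_i,X\eta_i\rangle$ is the canonical semifinite trace on the $Q$-linear operators. It satisfies $\Tr_Q(X^*X)=\Tr_Q(XX^*)$ also for operators between different modules. The same applies with $M$ in place of $Q$.

\begin{lemma}
\label{lem:trace}
Let $X$ be a positive $M$-linear operator on a covariant bimodule $\Hils$. Then $\Tr_Q(PXP)\le\Tr_M(X)$.
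\end{lemma}

\begin{proof}
Let $\xi$ and $\eta$ be fixed vectors. The normal functional $\omega(x)=\langle\xi,\eta x\rangle$ on $M$ is $\Gamma$-invariant, and
\[
\omega(\varphi(a)x)=\langle a^*\xi,\eta x\rangle=\langle\xi\varphi(a)^*,\eta x\rangle=\omega(x\varphi(a))
\]
for $a\in A$. So its density in $L^1M$ belongs to $L^1Q$. That is, $\omega$ factors through the $\tau$-preserving conditional expectation onto $Q$. Hence a $Q$-orthonormal generating family $(\eta_i)$ for $P\Hils$ is also $M$-orthonormal. Therefore, $\Tr_Q(PXP)=\sum_i\langle\eta_i,X\eta_i\rangle\le\Tr_M(X)$.
\end{proof}

Let $\mathcal L$ be the von Neumann algebra of right $Q$-linear operators on $L^2M$. Let $\mathcal J\subseteq\mathcal L$ be the norm-closed ideal generated by the positive elements of finite trace. The trace induces a homomorphism $\Tr_Q\colon\K_0(\mathcal J)\to\R$, as in Breuer's Fredholm theory \cite{Breuer}.

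We only use equivariant Kasparov cycles $(E,\pi,F)$ from $A$ to $M$ with unital $\pi$. This is no loss because we may compress cycles and homotopies by $\pi(1)$. Such a cycle gives a covariant bimodule $\Hils_E=E\otimes_ML^2M$.

\begin{proposition}
\label{pro:index}
Let $\varphi$ be rigid. There is a group homomorphism
\[
\ind_\varphi\colon\KK^\Gamma_0(A,M)\to\R
\]
with $\ind_\varphi[\varphi]=1$ that vanishes on all cycles for which $\Hils_E$ has no non-zero central vector.
\end{proposition}

We call $\ind_\varphi$ the \emph{diagonal index}.

\begin{proof}
The algebra $\mathcal L$ contains the left action of $M$, the right action of $\varphi(A)$, and the unitaries $v_g$ by which $\Gamma$ acts on $L^2M$. Form the Hilbert $\mathcal L$-module $\tilde E=E\otimes_M\mathcal L$. The formulas
\[
\xi\otimes y\mapsto\pi(a)\xi\otimes y,\qquad
\xi\otimes y\mapsto\xi\otimes\rho(\varphi(a))y,\qquad
\xi\otimes y\mapsto g(\xi)\otimes v_gy
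\]
define even adjointable operators on $\tilde E$. The adjointable operators act faithfully on $\tilde E\otimes_{\mathcal L}L^2M=\Hils_E$. There these three operators become $\pi(a)$, $\rho(\varphi(a))$ and $U_g$, and we use the same names for them on $\tilde E$. Let
\[
\Delta=\sum_{g\in\Sigma_\Gamma}|U_g-1|^2+\sum_{a\in\Sigma_A}|\pi(a)-\rho(\varphi(a))|^2.
\]
By \eqref{eq:rigid}, the kernel of $\Delta$ in $\Hils_E$ is the range of $P$, and the spectrum of $\Delta$ is contained in $\{0\}\cup[1/C,\infty)$. So $P$ is a continuous function of $\Delta$ and acts on $\tilde E$.

The operator $\tilde F=F\otimes1$ commutes with $\rho(\varphi(a))$. Since $\Comp(E)\otimes1\subseteq\Comp(\tilde E)$, it commutes with $\pi(a)$ and $U_g$ modulo $\Comp(\tilde E)$. Hence it commutes with $\Delta$ and $P$ modulo $\Comp(\tilde E)$. Thus $(P\tilde E,P\tilde FP)$ is a Kasparov cycle from $\C$ to $\mathcal L$.

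Next we show that the inner products in $P\tilde E$ belong to $\mathcal J$. For $\xi\in E$, define $T_\xi\colon L^2M\to\Hils_E$ by $\zeta\mapsto\xi\otimes\zeta$. Then $\langle\xi\otimes1,P(\xi\otimes1)\rangle=T_\xi^*PT_\xi$. Lemma~\ref{lem:trace} gives
\[
\Tr_Q(T_\xi^*PT_\xi)=\Tr_Q(PT_\xi T_\xi^*P)\le\Tr_M(T_\xi T_\xi^*)=\tau(\langle\xi,\xi\rangle)<\infty.
\]
The vectors $P(\xi\otimes1)$ generate $P\tilde E$. So $P\tilde E$ is a countably generated Hilbert $\mathcal J$-module, and $P\tilde FP$ has an index in $\K_0(\mathcal J)$. We let $\ind_\varphi(E,\pi,F)$ be the trace of this index.

For a homotopy, we perform the same construction over $\Cont([0,1],\mathcal L)$. Both the spectral gap and the condition that inner products lie in $\Cont([0,1],\mathcal J)$ may be checked at each point of $[0,1]$. So we get a homotopy of cycles over $\mathcal J$. Hence $\ind_\varphi$ is well defined on $\KK^\Gamma_0(A,M)$. It is clearly additive.

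If $\Hils_E$ has no non-zero central vector, then $P=0$ and the index vanishes. For the cycle $(M,\varphi,0)$, the index is the trace of the projection onto $L^2Q$, which is $1$.
\end{proof}

\subsection{Vanishing on the bootstrap class}

\begin{lemma}
\label{lem:split}
Let $\varphi(A)''$ be of type $\mathrm{II}_1$ and let $\Hils$ be a bimodule. Assume that there is a type~I von Neumann algebra $\mathcal T$ on $\Hils$ that contains $\rho(M)$ and commutes with $A$. Then $\Hils$ has no non-zero central vector.
\end{lemma}

\begin{proof}
Let $\xi$ be a central unit vector and let $\omega$ be its vector state on $\mathcal T$. If $u\in A$ is unitary and $w=\rho(\varphi(u))\in\mathcal T$, then
\[
\omega(w^*tw)=\langle u\xi,tu\xi\rangle=\omega(t)\qquad\text{for all }t\in\mathcal T.
\]
So the density $h$ of $\omega$ with respect to a faithful normal semifinite trace on $\mathcal T$ commutes with $\rho(\varphi(A)'')$. For small $\varepsilon>0$, the spectral projection $e$ of $h$ for $(\varepsilon,\infty)$ is non-zero, and it has finite trace. Then $e\mathcal Te$ is finite and of type~I. It therefore has a non-zero direct summand of the form $\Mat_k(Z)$ with commutative $Z$. Compression to this summand is a unital $^*$-antihomomorphism $\varphi(A)''\to\Mat_k(Z)$. This is impossible because a von Neumann algebra of type $\mathrm{II}_1$ contains $\Mat_{k+1}$ unitally.
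\end{proof}

\begin{theorem}
\label{the:obstruction}
Let $\varphi\colon A\to M$ be rigid and let $\varphi(A)''$ be of type $\mathrm{II}_1$. Let $B$ be a separable $\Gamma$-$\Cst$-algebra such that $[\varphi]=y\circ x$ for some $x\in\KK^\Gamma_0(A,B)$ and $y\in\KK^\Gamma_0(B,M)$. Then $B$ does not belong to $\Boot^\Gamma$, and it is not dualisable in $\KK^\Gamma$.
\end{theorem}

\begin{proof}
Suppose that $B\in\Boot^\Gamma$. We may then assume that $B$ is of type~I. Represent $x$ and $y$ by cycles $(E_1,\pi_1,F_1)$ and $(E_2,\pi_2,F_2)$. Their Kasparov product is a cycle on $E=E_1\otimes_BE_2$ with the representation $\pi_1\otimes1$. So $\Hils_E=E_1\otimes_B\Hils_2$ with $\Hils_2=E_2\otimes_ML^2M$. The commutant of $B$ on $\Hils_2$ is of type~I and contains $\rho(M)$. Let $\mathcal T$ be its image under the normal representation $t\mapsto1\otimes t$ on $\Hils_E$. Then Lemma~\ref{lem:split} applies. Proposition~\ref{pro:index} gives $1=\ind_\varphi[\varphi]=\ind_\varphi(y\circ x)=0$, a contradiction.

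Now suppose that $B$ has a dual $B^*$. Then $y\circ x=(\id_M\otimes x')\circ(y'\otimes\id_A)$ for some $x'\in\KK^\Gamma_0(B^*\otimes A,\C)$ and $y'\in\KK^\Gamma_0(\C,M\otimes B^*)$. Represent $x'$ by a non-degenerate representation on a Hilbert space $H$, and $y'$ on a Hilbert module $E'$. The bimodule of the product is $E'\otimes_{M\otimes B^*}(L^2M\otimes H)$. By Kasparov's Stabilisation Theorem, it embeds into $\ell^2\otimes L^2M\otimes H$, where $A$ acts only on $H$ and $M$ acts only on $L^2M$. Lemma~\ref{lem:split} applies with all bounded operators on $L^2M$ as $\mathcal T$, and we get the same contradiction.
\end{proof}

\begin{example}
\label{exa:torus}
Let $\sigma$ be the standard symplectic form on $\Z^{2n}$ for $n\ge2$, and let $\theta$ be irrational. The noncommutative torus $A_\theta$ is generated by unitaries with $u_xu_y=\exp(\pi\mathrm i\theta\sigma(x,y))u_{x+y}$. The group $\Gamma=\mathrm{Sp}_{2n}(\Z)$ acts on it by $g(u_x)=u_{gx}$. The canonical trace gives a $\mathrm{II}_1$-factor, and $\Z^{2n}\rtimes\Gamma$ has property~(T), see \cite{BHV}. Hence $A_\theta\notin\Boot^\Gamma$ by Lemma~\ref{lem:T_rigid} and Theorem~\ref{the:obstruction}.
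\end{example}

\section{Actions of Kazhdan groups on the CAR algebra}
\label{sec:CAR}

Let $\Gamma$ be an infinite countable group with property~(T). We need a substitute for the lattice $\Z^{2n}$ and its symplectic form in Example~\ref{exa:torus}.

\subsection{Modules from expander codes}

For a countable $\F_2[\Gamma]$-module $V$, let $\hat V$ be its compact dual group. The following condition is a variant of the criteria for relative property~(T) in terms of measures, compare \cite{CT}.

\begin{definition}
We call $V$ a \emph{Kazhdan module} if there is a finite subgroup $V_0\subseteq V$ such that all $\Gamma$-invariant probability measures $\mu$ on $\hat V$ satisfy
\begin{equation}
\label{eq:Kazhdan_module}
\mu(\hat V\setminus\{0\})\le8\,\mu\{\chi\in\hat V\mid\chi|_{V_0}\neq0\}.
\end{equation}
\end{definition}

A quotient of a Kazhdan module is again one because its dual is a closed invariant subgroup of $\hat V$.

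\begin{proposition}
\label{pro:modules}
Any countable $\F_2[\Gamma]$-module embeds into a Kazhdan module.
\end{proposition}

The proof uses the expander codes of Tanner and of Sipser and Spielman \cite{SS}, with Reed--Solomon codes at the vertices. It also produces an embedding of a free module into one of smaller rank. Such embeddings exist for all non-amenable groups by \cite{Bartholdi}.

\begin{proof}
There are $d\in4\Z_{>0}$ and $g_1,\dotsc,g_d\in\Gamma$, not necessarily distinct, with
\begin{equation}
\label{eq:gap}
\Bigl\|\frac1d\sum_{i=1}^d\pi(g_i)\Bigr\|\le\frac18
\end{equation}
for all unitary representations $\pi$ without non-zero invariant vectors. Indeed, take a finite symmetric generating set containing $1$, and list all words of a fixed large length four times each. Choose a finite field $\F$ of characteristic $2$ and distinct elements $t_1,\dotsc,t_d\in\F$.

Consider the bipartite graph with a left and a right copy of $\Gamma$ as vertices and with the edge set $I=\Gamma\times\{1,\dotsc,d\}$. The edge $(h,i)$ joins the left vertex $h$ to the right vertex $hg_i$. Each vertex meets one edge for each $i$, and $\Gamma$ acts on the graph by left translation. Let $\F[I]$ be the space of finitely supported functions $I\to\F$.

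Let $W_k$ be the space of pairs $(p,q)$ of finitely supported functions from $\Gamma$ to the polynomials over $\F$ of degree less than $k$. This is a free $\F[\Gamma]$-module of rank $2k$. Define a module homomorphism
\[
\partial\colon W_{3d/4}\to\F[I],\qquad\partial(p,q)(h,i)=p_h(t_i)+q_{hg_i}(t_i).
\]

We claim that $\partial$ is injective. Let $\partial(p,q)=0$ and let $X$ and $Y$ be the supports of $p$ and $q$. A non-zero polynomial of degree less than $3d/4$ is non-zero at more than $d/4$ of the points $t_i$. So each vertex in $X$ meets more than $d/4$ edges that lead to $Y$, and vice versa. Since $\Gamma$ is infinite, \eqref{eq:gap} applies to the right regular representation. Hence the number $e(X,Y)$ of edges between $X$ and $Y$ satisfies
\[
\frac d4\max\{|X|,|Y|\}\le e(X,Y)\le\frac d8\sqrt{|X|\,|Y|}.
\]
This forces $X=Y=\emptyset$, as claimed.

Thus $\F[\Gamma]^d$ contains a free module of rank $3d/2$ and, in particular, a copy of $\F[\Gamma]^d\oplus\F[\Gamma]$. By iteration, it contains a free module of infinite rank. Let
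\[
V=\F[I]/\partial W_{d/4}.
\]
This contains $W_{3d/4}/W_{d/4}\cong\F[\Gamma]^d$, and hence a free $\F_2[\Gamma]$-module of infinite rank. So any countable module embeds into a quotient of $V$. It remains to show that $V$ is a Kazhdan module.

Using the trace $\F\to\F_2$, we identify $\hat V$ with the group of functions $c\colon I\to\F$ with the following property: at each vertex, the values $c_1,\dotsc,c_d$ on the adjacent edges satisfy $\sum_ic_ip(t_i)=0$ for all polynomials $p$ of degree less than $d/4$. By Lagrange interpolation, either all $c_i$ vanish or more than $d/4$ of them are non-zero. In the second case we call $c$ \emph{active} at this vertex.

Let $\Omega_l$ and $\Omega_r$ be the sets of those $c$ that are active at the left and the right vertex $1$, respectively. Let $V_0$ be the image in $V$ of the $\F$-span of the edges at these two vertices. Then $c|_{V_0}\neq0$ if and only if $c\in\Omega_l\cup\Omega_r$.

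By ergodic decomposition, it suffices to check \eqref{eq:Kazhdan_module} for ergodic $\mu$. Let $m=\max\{\mu(\Omega_l),\mu(\Omega_r)\}$. The number $\beta_i=\mu\{c\mid c(h,i)\neq0\}$ does not depend on $h$. Counting non-zero edges at a vertex gives $dm/4\le\sum_i\beta_i$. If $c(1,i)\neq0$, then $c\in\Omega_l\cap g_i\Omega_r$. We apply \eqref{eq:gap} to the orthogonal complement of the constants in $L^2(\mu)$ and get
\[
\frac m4\le\frac1d\sum_{i=1}^d\mu(\Omega_l\cap g_i\Omega_r)\le m^2+\frac m8.
\]
So $m\ge1/8$ or $m=0$. If $m=0$, then almost every $c$ is nowhere active, that is, $\mu$ is concentrated at $0$. In both cases \eqref{eq:Kazhdan_module} holds.
\end{proof}

\subsection{A rigid Heisenberg group}

By Proposition~\ref{pro:modules}, there are an infinite Kazhdan module $V$ and a Kazhdan module $Z$ that contains $V\otimes_{\F_2}V$ with the diagonal action. Let $N=V\times V\times Z$ with the multiplication
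\[
(a,b,z)\cdot(a',b',z')=(a+a',b+b',z+z'+a\otimes b').
\]
This is a nilpotent $2$-group and hence locally finite. So $\Cst(N)$ is an AF-algebra. The group $\Gamma$ acts on $N$ by automorphisms.

\begin{proposition}
\label{pro:N}
The group $N$ has the following properties.
\begin{enumerate}
\item If $\Lambda\to\Gamma$ is a surjection from a countable group with property~\textup{(T)}, then $N\rtimes\Lambda$ has property~\textup{(T)}.
\item The group von Neumann algebra $L(N)$ is of type $\mathrm{II}_1$.
\item Homomorphisms to finite $2$-groups separate the points of $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a unitary representation of $N\rtimes\Lambda$ with almost invariant vectors. By property~(T) for $\Lambda$, we may choose these unit vectors $\xi$ to be $\Lambda$-invariant. Let $W$ be one of the three subgroups $V\times0\times0$, $0\times V\times0$ and $0\times0\times Z$. It is a Kazhdan module; let $W_0$ be its finite subgroup from the definition. The spectral measure of $\xi$ on $\hat W$ is $\Gamma$-invariant. So \eqref{eq:Kazhdan_module} says that
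\[
\|\xi-P_W\xi\|^2\le8\|\xi-P_{W_0}\xi\|^2,
\]
where $P_W$ and $P_{W_0}$ project onto the invariant vectors of these subgroups. Thus we may choose $\xi$ with $\|w\xi-\xi\|\le1/6$ for all $w$ in the three subgroups. Each $n\in N$ is a product of three such elements, so that $\|n\xi-\xi\|\le1/2$. Hence the projection of $\xi$ onto the $N$-invariant vectors is non-zero. It is also $\Lambda$-invariant.

(2) The commutator of $(a,b,z)$ and $(a',b',z')$ is $(0,0,a\otimes b'+a'\otimes b)$. Since $V$ is infinite, all conjugacy classes outside $Z$ are infinite. So the centre of $L(N)$ is $L(Z)$, and the centre-valued trace is the canonical expectation onto $L(Z)$. The elements $(a,0,0)$ give infinitely many unitaries that are orthonormal for the centre-valued trace. An algebra of $k\times k$-matrices over a commutative algebra has at most $k^2$ such unitaries. Hence $L(N)$ has no direct summand of type~I.

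(3) Let $\alpha,\beta\colon V\to\F_2$ be linear and let $\chi\colon Z\to\F_2$ be a linear extension of $\alpha\otimes\beta$. Then $(a,b,z)\mapsto(\alpha(a),\beta(b),\chi(z))$ is a homomorphism to the Heisenberg group of order $8$. These homomorphisms detect all elements with $a\neq0$ or $b\neq0$. A non-zero $z\in V\otimes V$ is detected by some $\alpha\otimes\beta$, and $z\notin V\otimes V$ is detected with $\alpha=\beta=0$.
\end{proof}

\begin{lemma}
\label{lem:CAR}
There are an action of $\Gamma$ on $B=\Mat_{2^\infty}$ and a unital equivariant embedding $\Cst(N)\subseteq B$ such that the trace of $B$ restricts to the canonical trace of $\Cst(N)$. Furthermore, $B$ has a dense $\Gamma$-invariant subalgebra that is a directed union of finite-dimensional $\Cst$-algebras.
\end{lemma}

\begin{proof}
Choose a countable $\Gamma$-invariant set of homomorphisms from $N$ to finite $2$-groups that separates points, and enumerate it. Let $N_j$ be the intersection of the first $j$ kernels. Let $D\subseteq\ell^\infty(N)$ be the closure of $\bigcup_j\Cont(N/N_j)$. It is invariant under left translations and under $\Gamma$. So $\Gamma$ acts on $B=D\rtimes N$, extending its action on $\Cst(N)$. The uniform measures on $N/N_j$ give a trace on $B$ that restricts to the canonical trace on $\Cst(N)$. The dense subalgebra is the union of the algebras $\Cont(N/N_j)\rtimes L$ for finite subgroups $L\subseteq N$.

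Given $L$, we have $L\cap N_j=\{1\}$ for large $j$. Then $L$ acts freely on $N/N_j$, so that there is a set of coset representatives $R\subseteq N$ with $LR=R$. The elements $e_{s,t}=u_s1_{N_j}u_t^*$ for $s,t\in R$ are matrix units with $\sum_se_{s,s}=1$. Their span contains $\Cont(N/N_j)$ and $u_l=\sum_te_{lt,t}$ for $l\in L$. Thus each finite subset of $B$ is approximately contained in a unital full matrix algebra whose size is a power of $2$. Since $B$ is separable and infinite-dimensional, Glimm's theorem \cite{Glimm} gives $B\cong\Mat_{2^\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the:CAR}}]
Now $\Gamma$ is any countable group with an infinite Kazhdan subgroup $\Gamma_0$. Construct $N$ and $B$ for $\Gamma_0$. Give
\[
B'=\bigotimes_{\Gamma/\Gamma_0}B\cong\Mat_{2^\infty}
\]
the coinduced action of $\Gamma$. The tensor factor at the trivial coset is $\Gamma_0$-equivariantly isomorphic to $B$. Let $M$ be the weak closure of $B'$ for its unique trace. The composite map $\varphi\colon\Cst(N)\to B'\to M$ is rigid for $\Gamma_0$ by Lemma~\ref{lem:T_rigid} and Proposition~\ref{pro:N}.(1). Its image generates $L(N)$, which is of type $\mathrm{II}_1$. Theorem~\ref{the:obstruction} shows that $B'\notin\Boot^{\Gamma_0}$ and that $B'$ is not dualisable in $\KK^{\Gamma_0}$. Restriction preserves both properties, so that $B'\notin\Boot^\Gamma$ and $B'$ is not dualisable in $\KK^\Gamma$.

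The algebra $B'$ inherits the last property in Lemma~\ref{lem:CAR}. If $H\subseteq\Gamma$ is finite, then $B'$ is therefore the closure of an increasing union of $H$-invariant finite-dimensional subalgebras. The trace-preserving expectations onto them are $H$-equivariant. So $B'$ is their homotopy colimit in $\KK^H$ by \cite[Section 2.4]{MN1}, and $B'\in\Boot^H$.
\end{proof}

\section{Connected Lie groups}
\label{sec:Lie}

Let $G$ be a connected Lie group with a non-compact simple factor $S$ that has property~(T). By \cite{Borel}, there is a torsion-free cocompact lattice $\Gamma\subseteq S$. Let $\Lambda$ be its preimage in the universal covering group $\tilde S$. Property~(T) passes from $S$ to $\tilde S$ and to the lattices $\Gamma$ and $\Lambda$, see \cite[Section 1.7]{BHV}. By Levi's Theorem, the covering $\tilde S\to S$ lifts to a homomorphism $\tilde S\to G$. So we may restrict $G$-actions to $\Lambda$.

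Let $N$ be the group constructed for $\Gamma$ in Section~\ref{sec:CAR} and let
\[
Y=\Ind_\Gamma^S\Cst(N)=\{y\in\Cont(S,\Cst(N))\mid y(sg)=g^{-1}(y(s))\text{ for }s\in S,\ g\in\Gamma\}.
\]
This is a separable, unital, nuclear $\Cst$-algebra whose centre contains $\Cont(S/\Gamma)$. The group $G$ acts on it through left translations on $S$. Evaluation at $1\in S$ gives a $\Lambda$-equivariant homomorphism
\[
\varphi\colon Y\twoheadrightarrow\Cst(N)\subseteq L(N).
\]
In order to prove that it is rigid, we must control invariant measures near the base point $o\in S/\Gamma$. The argument is of the kind used by Ioana and Shalom \cite{IS}.

\begin{lemma}
\label{lem:base_point}
There are a neighbourhood $O$ of $o$ and $\delta>0$ such that
\[
\mu((S/\Gamma)\setminus O)\ge\delta\,\mu((S/\Gamma)\setminus\{o\})
\]
for all finite $\Gamma$-invariant measures $\mu$ on $S/\Gamma$.
\end{lemma}

\begin{proof}
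Otherwise, removing the atom at $o$ and normalising gives invariant probability measures $\mu_n$ on $(S/\Gamma)\setminus\{o\}$ that converge weakly to the point mass at $o$. Let $\mathfrak s$ be the Lie algebra of $S$. Choose a Borel map $\ell\colon(S/\Gamma)\setminus\{o\}\to\mathbb P(\mathfrak s)$ with $\ell(\exp(x)o)=[x]$ for all small $x\neq0$. For each $g\in\Gamma$, we have $\ell\circ g=\Ad(g)\circ\ell$ on a punctured neighbourhood of $o$. Hence any weak limit point of the measures $\ell_*\mu_n$ is a $\Gamma$-invariant probability measure on $\mathbb P(\mathfrak s)$.

By Furstenberg's Lemma, the stabiliser in $\mathrm{PGL}(\mathfrak s)$ of a probability measure is compact or has a subgroup of finite index that preserves a non-zero proper subspace. The first case is impossible because $\Gamma$ is infinite and discrete in $\mathrm{PGL}(\mathfrak s)$. In the second case, the subspace is an ideal in $\mathfrak s$ by the Borel Density Theorem, although $\mathfrak s$ is simple. Both results may be found in \cite[Section 3.2]{Zimmer}.
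\end{proof}

\begin{proposition}
\label{pro:Y_rigid}
The homomorphism $\varphi\colon Y\to L(N)$ is rigid for $\Lambda$. Hence $Y\notin\Boot^G$.
\end{proposition}

\begin{proof}
The inclusion $\Cst(N)\to L(N)$ is rigid for $\Lambda$ by Lemma~\ref{lem:T_rigid} and Proposition~\ref{pro:N}.(1). Take finite subsets of $\Lambda$ and $\Cst(N)$ as in Definition~\ref{def:rigid}. Enlarge the first one to a generating set $\Sigma_\Lambda$. Let $\Sigma_Y$ consist of lifts of the elements of the second one and of a function $f\in\Cont(S/\Gamma)$ with $f(o)=0$ and $f=1$ outside $O$.

Let $\Hils$ be a covariant bimodule for $\varphi$. For $\xi\in\Hils$, let $\varepsilon(\xi)$ be the square root of the expression in brackets in \eqref{eq:rigid}. This is a seminorm with $\varepsilon(\xi)\lesssim\|\xi\|$. Here $\lesssim$ means an inequality up to a constant that depends neither on $\Hils$ nor on $\xi$. We move $\xi$ to a fixed vector in three steps.

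First, let $\xi_1$ be the projection of $\xi$ onto the $\Lambda$-invariant vectors. Property~(T) gives $\|\xi-\xi_1\|\lesssim\varepsilon(\xi)$, and hence $\varepsilon(\xi_1)\lesssim\varepsilon(\xi)$.

Secondly, let $R$ be the spectral projection of $\{o\}$ for the action of $\Cont(S/\Gamma)$, and let $\xi_2=R\xi_1$. The spectral measure of $\xi_1$ is $\Gamma$-invariant. Since $\varphi(f)=0$, Lemma~\ref{lem:base_point} gives
\[
\|\xi_1-\xi_2\|^2\le\delta^{-1}\|f\xi_1\|^2\le\delta^{-1}\varepsilon(\xi_1)^2.
\]
Hence $\varepsilon(\xi_2)\lesssim\varepsilon(\xi)$.

Thirdly, $R$ commutes with $Y$, $L(N)$ and $\Lambda$, and $Y$ acts on $R\Hils$ through its fibre $\Cst(N)$ at $o$. So $R\Hils$ is a covariant bimodule for $\Cst(N)\to L(N)$. It therefore contains a fixed vector $\xi_3$ with $\|\xi_2-\xi_3\|\lesssim\varepsilon(\xi_2)$. This vector is fixed for $\varphi$ as well. Altogether, $\|\xi-P\xi\|\le\|\xi-\xi_3\|\lesssim\varepsilon(\xi)$. Thus $\varphi$ is rigid.

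Since $\varphi(Y)''=L(N)$ is of type $\mathrm{II}_1$, Theorem~\ref{the:obstruction} gives $Y\notin\Boot^\Lambda$. Then $Y\notin\Boot^G$ by Proposition~\ref{pro:localising}.
\end{proof}

\begin{lemma}
\label{lem:Y_compact}
The algebra $Y$ belongs to $\Boot^K$ for any compact subgroup $K\subseteq G$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is torsion-free, $K\backslash S\to K\backslash S/\Gamma$ is a covering of a compact manifold with deck group $\Gamma$. View $Y$ as a $\Cont(K\backslash S/\Gamma)$-algebra. Let $X$ be a locally closed subset of an evenly covered open set. Lift it to $K\backslash S$ and let $X'\subseteq S$ be the preimage of the lift. The restriction of $Y$ to $X$ is $\Cont_0(X')\otimes\Cst(N)$, with $K$ acting trivially on the second factor. This belongs to $\Boot^K$ because AF-algebras satisfy the UCT.

A finite cover by evenly covered open sets gives a finite chain of $K$-invariant ideals in $Y$ with subquotients of this form. The resulting extensions are semisplit by nuclearity, and averaging over $K$ makes the sections equivariant. So $Y\in\Boot^K$ by Proposition~\ref{pro:localising}.
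\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the:Lie}.(2)}]
Let $Y'$ be a cone of $\mathsf D\otimes\id\colon\mathsf P\otimes Y\to Y$. We may choose it nuclear by Proposition~\ref{pro:localising}. It is zero in $\KK^K$ because $\mathsf D$ is invertible there. Lemmas \ref{lem:Y_compact} and \ref{lem:gamma_part} give $\mathsf P\otimes Y\in\Boot^G$, whereas $Y\notin\Boot^G$ by Proposition~\ref{pro:Y_rigid}. Hence $Y'\notin\Boot^G$.

By \cite[Theorem 2.1]{Meyer}, any action on a separable nuclear $\Cst$-algebra is $\KK^G$-equivalent to an action on a non-zero, stable Kirchberg algebra. For $Y'$, this Kirchberg algebra is $\KK$-equivalent to $0$. So it is isomorphic to $\mathcal O_2\otimes\Comp$ by the Kirchberg--Phillips Theorem \cite{Phillips}.
\end{proof}

\end{document}
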